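# The Generalized Spectral Conjecture via a local-global principle for polynomial matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a unital subring of $\mathbb R$ and let $G$ be a finite group. We determine which square matrices $A$ over $S[G]$ are strong shift equivalent to a $G$-primitive matrix. The answer is a local-global principle for $I-tA$: the only obstructions are sign conditions at $t=0$ and a Perron condition at the first point where $I-tA$ is singular. For trivial $G$, this proves the Spectral Conjecture and the strong form of the Generalized Spectral Conjecture of Boyle and Handelman, over every $S$.

As an application, we solve realization problems of Boyle and Schmieding for mixing finite group extensions of shifts of finite type.

**Keywords.** non-negative matrix, polynomial semiring, local-global principle, strong shift equivalence

## 1 Introduction

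Non-negative matrices describe Markov chains, weighted automata and shifts of finite type. In each setting one wants to know which algebraic data such a matrix can carry. The basic case is that of a *primitive* matrix, a non-negative matrix with a strictly positive power.

Let $S$ be a unital subring of $\mathbb R$. Suppose $\Lambda=(\lambda_1,\dots,\lambda_k)$ is the non-zero spectrum of a primitive matrix over $S$, and write $s_n=\sum_i\lambda_i^n$. Then:

1. one $\lambda_i$ is positive and exceeds all the others in modulus;
2. $\prod_i(1-\lambda_it)\in S[t]$;
3. if $S=\mathbb Z$, then $\sum_{d\mid n}\mu(n/d)s_d\ge0$ for all $n$, where $\mu$ is the Möbius function; if $S\neq\mathbb Z$, then $s_n\ge0$, and $s_n>0$ implies $s_{jn}>0$, for all $n,j\ge1$.

The *Spectral Conjecture* of Boyle and Handelman [2] asserts that these conditions are sufficient. They proved it for $S=\mathbb R$ and in a number of other cases. Kim, Ormes and Roush [11] proved it for $\mathbb Z$ and $\mathbb Q$, and Laffey [12] gave a constructive treatment over $\mathbb R$.

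The spectrum does not see Jordan blocks or ideal classes. These are retained by *strong shift equivalence*, the equivalence relation generated by $XY\sim YX$ for rectangular matrices $X,Y$ over the given ring. The *Generalized Spectral Conjecture* asserts that every matrix over $S$ whose non-zero spectrum satisfies conditions 1–3 is strong shift equivalent over $S$ to a primitive matrix. Its weak form asks only for the coarser relation of shift equivalence. Boyle and Handelman [3] established many cases of the weak form, and Boyle and Schmieding [4] showed that the two forms are equivalent. To our knowledge, the Spectral Conjecture has remained open for general $S$, and the generalized conjecture even for $\mathbb Z$ and $\mathbb R$; see the surveys [1, 7].

In this paper we prove both conjectures for every $S$. We do so in the larger setting of group rings of finite groups, which need not be abelian.

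Our use of a multiplier echoes the proof of Dong's local-global principle for homogeneous linear equations over $\mathbb N[X]$ [8]. There, the equation is first solved in a larger semiring, where the only obstructions are local. A multiplier supplied by Pólya's theorem [10, Theorem 56] then turns positivity of values into positivity of coefficients. Our proof has a similar division. In Sections 4 and 5 we solve our problem over a ring of convergent power series, and in Section 6 a multiplier returns us to non-negative polynomials.

A multiplier costs nothing in a homogeneous equation, but here it would change $\det(I-tA)$. We therefore multiply one column by a series $1/g$, and compensate exactly by adding one vertex to the graph of the matrix. Appendix B compares the method with earlier work.

The motivation for group rings comes from symbolic dynamics, where $G$-primitive matrices over $\mathbb Z[G]$ present the mixing $G$-extensions of shifts of finite type. Boyle and Schmieding [5] asked which algebraic invariants these matrices realize. In Section 7 we answer their questions on nilpotent summands, determinants and shift equivalence classes.

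## 2 Main results

Throughout, $S$ is a unital subring of $\mathbb R$, $G$ is a finite group and $R=S[G]$. Either $S=\mathbb Z$ or $S$ is dense in $\mathbb R$. A vector, matrix or series is *non-negative* if all its real coefficients are. Write $R_+$ for the non-negative part of $R$. A square matrix over $R_+$ is *$G$-primitive* if, in some power of it, every element of $G$ has a positive coefficient in every entry.

Let $x\mapsto\bar x$ be the augmentation $\mathbb R[G]\to\mathbb R$, extended to matrices and series. Let $\tilde A$ be the real matrix obtained from $A$ through the regular representation of $G$.

Denote by $\mathcal C$ the set of conjugacy classes of $G$. For a square matrix $X$ over $\mathbb R[G]$, define $\operatorname{tr}X\in\mathbb R^{\mathcal C}$ as follows: its $C$-coordinate is the sum of the coefficients of the elements of $C$ in the diagonal entries of $X$. Then $\operatorname{tr}XY=\operatorname{tr}YX$. Let $C^j$ be the class of $j$-th powers of elements of $C$, and let $\psi_j$ be the linear map of $\mathbb R^{\mathcal C}$ induced by $C\mapsto C^j$. The *traces* and *net traces* of $A$ are
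$$s_n=\operatorname{tr}A^n,\qquad o_n=\frac1n\sum_{d\mid n}\mu(n/d)\,\psi_{n/d}(s_d).$$
Consider the following conditions.

- **(P)** $\bar A$ has an eigenvalue $\lambda>0$ that is an algebraically simple eigenvalue of $\tilde A$ and exceeds the modulus of every other eigenvalue of $\tilde A$.
- **(T)** If $S=\mathbb Z$: $o_n\ge0$ for all $n$. If $S\ne\mathbb Z$: $s_n\ge0$, and $s_n(C)>0$ implies $s_{jn}(C^j)>0$, for all $n,j,C$.

Our first result is the local-global principle. It is proved in Section 6.

**Theorem 2.1.** *A square matrix $A$ over $R$ is strong shift equivalent over $R$ to a $G$-primitive matrix if and only if it satisfies (P) and (T).*

For trivial $G$, these are conditions 1 and 3 of the introduction. Condition 2 provides a companion matrix over $S$ with spectrum $\Lambda$. Our second result follows at once.

**Theorem 2.2.** *The Spectral Conjecture and the strong form of the Generalized Spectral Conjecture hold for every unital subring of $\mathbb R$.*

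The last two results are proved in Section 7.

**Theorem 2.3.** *Let $A$ be a $G$-primitive matrix over $\mathbb Z[G]$. Each of the following matrices is strong shift equivalent over $\mathbb Z[G]$ to a $G$-primitive matrix:*

1. *$A\oplus J$, for every nilpotent $J$ over $\mathbb Z[G]$;*
2. *for abelian $G$, every $B$ over $\mathbb Z[G]$ with $\det(I-tB)=\det(I-tA)$.*

*Moreover, for abelian $G$, a polynomial $1-c_1t-\dots-c_kt^k$ over $\mathbb Z[G]$ is $\det(I-tB)$ for some $G$-primitive $B$ if and only if the companion matrix of $x^k-c_1x^{k-1}-\dots-c_k$ satisfies (P) and (T).*

**Theorem 2.4.** *Given $G$ and a square matrix over $\mathbb Z[G]$, it is decidable whether the matrix is strong shift equivalent over $\mathbb Z[G]$ to a $G$-primitive matrix.*

## 3 Preliminaries

Omitted proofs are in Appendix A.

### 3.1 Polynomial matrices

Let $E_{ij}$ denote the matrix units. For a ring $\mathcal A$, let $\mathrm{El}_m(\mathcal A)$ be the group generated by the $m\times m$ matrices $I+xE_{ij}$ with $i\ne j$ and $x\in\mathcal A$. Two square matrices over $R[t]$ are *equivalent* if, after both are padded with identity blocks to some common size $m$, one is obtained from the other by left and right multiplication by elements of $\mathrm{El}_m(R[t])$.

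**Lemma 3.1** (Boyle and Schmieding [6]). *Square matrices $A,B$ over a ring are strong shift equivalent over that ring if and only if $I-tA$ and $I-tB$ are equivalent.*

**Lemma 3.2.** *Let $B$ be a square matrix over $tR_+[t]$ with no zero entry in its last row or column. Suppose that for some $\ell$, all monomials $ht^\ell$ and $ht^{\ell+1}$ with $h\in G$ occur in its last diagonal entry. Then $I-B$ is equivalent to $I-tA'$ for a $G$-primitive $A'$.*

### 3.2 Trace series

For a square matrix $X$ over $\mathbb R[G][[t]]$ with $X(0)=I$, put
$$\tau(X)=-\operatorname{tr}\log X=\sum_{n\ge1}\tau_n(X)\frac{t^n}{n}.$$
Its derivative is $-\operatorname{tr}(X^{-1}\,dX/dt)$, so
$$\tau(XY)=\tau(X)+\tau(Y)=\tau(X\oplus Y).$$
We also use the following direct consequences of the definition.

- $\tau_n(I-tA)=s_n$, and the coordinates of $\tau(X)$ sum to $-\log\det\bar X$.
- For $c\in\mathbb R$ and $h\in G$, we have $\tau_n(1-cht^j)=jc^{n/j}\operatorname{tr}(h^{n/j})$ if $j\mid n$, and $0$ otherwise.
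- If $X\equiv Y \pmod{t^n}$, then $\tau_n(X)-\tau_n(Y)=-n\operatorname{tr}\,[t^n](X-Y)$.

Let $e=|G|^{-1}\sum_{h\in G}h$. This is a central idempotent with $xe=\bar xe$. Put $\pi=\operatorname{tr}e$, so that $\pi(C)=|C|/|G|$. For a constant vector or matrix, $\|\cdot\|$ is the sum of the absolute values of its real coefficients.

**Lemma 3.3.** *Let $A$ have size $k$ and satisfy (P). If the eigenvalues of $\tilde A$ other than $\lambda$ have modulus at most $\theta$, then $\|s_n-\lambda^n\pi\|\le k|G|\theta^n$.*

### 3.3 Convergent series

Fix a radius $r>0$, with $r<1$ if $S=\mathbb Z$. Its value will be specified in Section 5. For a series $X=\sum X_nt^n$ put $\|X\|=\sum\|X_n\|r^n$. This norm is submultiplicative, and $\|\operatorname{tr}X\|\le\|X\|$. Let $\mathcal B$ be the ring of series in $R[[t]]$ of finite norm.

Put $\varepsilon_n=1/2$ if $S=\mathbb Z$, and $\varepsilon_n=(2r)^{-n}$ otherwise. Every real number lies within $\varepsilon_n$ of $S$, and $\sum\varepsilon_nr^n<\infty$.

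**Definition 3.4.** A matrix $X\in M_m(\mathcal B)$ is *approximable* if for all $N$ and $\delta>0$ there is $X'\in\mathrm{El}_m(R[t])$ with $X'\equiv X\pmod{t^N}$ and $\|X'-X\|<\delta$.

Every element of $\mathrm{El}_m(\mathcal B)$ is approximable: truncate its elementary factors.

## 4 Local-global principle for elementary matrices

In this section $m\ge2$. We show that an invertible matrix over $\mathcal B$ with constant term $I$ is approximable as soon as its trace series vanishes. Implied constants depend only on $m$ and $G$.

**Lemma 4.1.** *Let $N\ge1$ and $Z\in t^NM_m(\mathcal B)$ with $\operatorname{tr}Z=0$. There is $U\in\mathrm{El}_m(\mathcal B)$ with $\tau(U)=0$ and $U\equiv I+Z\pmod{t^{2N}}$. If $\|Z\|\le1$, then also $\|U-I-Z\|=O(\|Z\|^2)$.*

*Proof.* Call a matrix a *piece* if it has the form $xE_{ij}$ or
$$(I+yE_{ji})\,xE_{ij}\,(I-yE_{ji})=xE_{ij}-xyE_{ii}+yxE_{jj}-yxyE_{ji},$$
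where $i\neq j$, $x\in t^N\mathcal B$ and $y\in G$. A piece $Y$ has $Y^2=0$ and $\operatorname{tr}Y=0$. Hence $\tau(I+Y)=0$, and clearly $I+Y\in\mathrm{El}_m(\mathcal B)$.

Let $z\in t^NS[[t]]$ have finite norm, and let $h'=yhy^{-1}$. Taking $x=zhy^{-1}$ shows that $z(h'E_{jj}-hE_{ii})$ is a sum of three pieces when $i\ne j$. When $i=j$, pass through a second index to get six pieces.

Fix a representative $h_C$ of each class $C$. Since $\operatorname{tr}Z=0$, the diagonal part of $Z$ is a sum of terms $z(hE_{ii}-h_CE_{11})$ with $h\in C$, where $z$ is the coefficient of $h$ in $Z_{ii}$. So $Z$ is a sum of $O(1)$ pieces $Y$, each of norm $O(\|Z\|)$. Let $U$ be the product of the matrices $I+Y$. ∎

**Lemma 4.2.** *Let $X\in I+tM_m(R[[t]])$ satisfy $\tau_n(X)=0$ for $n<N$. There is $U\in\mathrm{El}_m(\mathcal B)$ with $U(0)=I$, $\tau(U)=0$ and $UX\equiv I\pmod{t^N}$. In particular, $\tau_N(X)\in N\cdot S^{\mathcal C}$.*

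*Proof.* Suppose $X\equiv I+X_nt^n\pmod{t^{n+1}}$ with $n<N$. Then $-n\operatorname{tr}X_n=\tau_n(X)=0$. Lemma 4.1 with $Z=-X_nt^n$ removes this term without changing $\tau$. Repeat for $n=1,\dots,N-1$. Finally, $\tau_N(X)=-N\operatorname{tr}\,[t^N](UX)$. ∎

**Proposition 4.3.** *If $X\in\mathrm{GL}_m(\mathcal B)$, $X(0)=I$ and $\tau(X)=0$, then $X$ is approximable.*

*Proof.* We first prove a contraction estimate. Let $Y=I+Z$ with $Z\in t^NM_m(\mathcal B)$ and $\|Z\|\le1/2$. Expanding the logarithm gives $\|\operatorname{tr}Z\|\le\|\tau(Y)\|+\|Z\|^2$. Put
$$Z'=\sum_C(\operatorname{tr}Z)(C)\,h_CE_{11}.$$
Then $Z'-Z$ has trace zero and norm at most $1$. Lemma 4.1 applied to it gives $U\in\mathrm{El}_m(\mathcal B)$ with $U\equiv I\pmod{t^N}$, $\tau(U)=0$ and $UY-I=Z'+O(\|Z\|^2)$. Thus, for a constant $\Gamma\ge1$,
$$\|UY-I\|\le\Gamma\bigl(\|Y-I\|^2+\|\tau(Y)\|\bigr).\tag{1}$$

Let $0<\delta\le1/(8\Gamma)$, and let $N$ be any integer so large that
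$$\eta:=m^2|G|\sum_{n\ge N}\varepsilon_nr^n\le\frac{\delta}{8\Gamma}.$$
By Lemma 4.2, there is $U_0\in\mathrm{El}_m(\mathcal B)$ such that $X^*=U_0X$ is congruent to $I$ modulo $t^N$ and has $\tau(X^*)=0$.

For $\nu\in[0,1]$, the matrix $X^*(\nu t)$ has real coefficients and zero trace series. Both it and its inverse are norm-continuous in $\nu$. We round it multiplicatively. Choose $H_\nu=\sum_{n\ge N}H_{\nu,n}t^n$, with all real coefficients of $H_{\nu,n}$ bounded by $\varepsilon_n$ in absolute value, such that
$$Y_\nu=X^*(\nu t)(I+H_\nu)$$
has coefficients in $R$. This can be done recursively, because $[t^n]Y_\nu$ is $H_{\nu,n}$ plus terms already chosen. Take $H_0=H_1=0$, so that $Y_0=I$ and $Y_1=X^*$.

We have $\|H_\nu\|\le\eta$ and $\|\tau(Y_\nu)\|=\|\tau(I+H_\nu)\|\le2\eta$. By uniform continuity, $[0,1]$ has a finite subdivision whose consecutive points $\nu,\nu'$ satisfy $\|X^*(\nu t)^{-1}X^*(\nu't)-I\|\le\eta$. For such points,
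$$\|Y_\nu^{-1}Y_{\nu'}-I\|\le\frac{(1+\eta)^2}{1-\eta}-1\le4\eta .$$

We claim that for each subdivision point $\nu$ there is $U\in\mathrm{El}_m(\mathcal B)$ with $U\equiv I\pmod{t^N}$, $\tau(U)=0$ and $\|UY_\nu-I\|\le\delta$. This is clear at $0$. If it holds at $\nu$, then $\|UY_{\nu'}-I\|\le\delta+5\eta\le2\delta$. By (1), a further left factor reduces this to at most $\Gamma(4\delta^2+2\eta)\le\delta$. This proves the claim.

At $\nu=1$ we get $UU_0X=I+Z$ with $Z\equiv0\pmod{t^N}$ and $\|Z\|\le\delta$. So $(UU_0)^{-1}=X(I+Z)^{-1}$ lies in $\mathrm{El}_m(\mathcal B)$, agrees with $X$ modulo $t^N$, and is within $2\delta\|X\|$ of $X$. As $\delta$ is arbitrarily small and $N$ is arbitrarily large, $X$ is approximable. ∎

## 5 Realization over convergent series

In this section $A$ satisfies (P) and (T), and $\lambda>1$ if $S=\mathbb Z$. We divide the traces of $A$ among three objects: a multiplier $g$, finitely many short loops, and one series with positive coefficients.

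### 5.1 The multiplier

**Lemma 5.1.** *There are reals $0<\theta<\rho<\lambda$ and a central polynomial*
$$g=1-b,\qquad b=c\,(t^\ell+t^{\ell+1})\sum_{h\in G}h,\qquad c\in S,\ c>0,\ \ell\ge1,$$
*with the following properties.*

1. *The eigenvalues of $\tilde A$ other than $\lambda$ have modulus less than $\theta$. If $S=\mathbb Z$, then $\theta>\sqrt\lambda$.*
2. *The point $1/\rho$ is a simple zero of $\bar g$, and the other zeros have modulus greater than $1/\theta$.*
3. *The sequence $p_n=s_n-\tau_n(g)$ satisfies (T) in place of $s_n$.*

*Proof.* Choose $0<\theta<\lambda$ as in (1), and fix $\theta<\rho_1<\rho_2<\lambda$. The positive zero $1/\rho$ of $\bar g$ is determined by $c=\rho^{\ell+1}/(|G|(1+\rho))$. For every large $\ell$, some $c\in S$ gives $\rho\in[\rho_1,\rho_2]$. This follows from density if $S\ne\mathbb Z$, and from $\rho_1>1$ if $S=\mathbb Z$.

The zero $1/\rho$ is simple. By the triangle inequality, it is the only zero in $|t|\le1/\rho$.

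Since $g=(1-e)+\bar ge$, the vector $\tau_n(g)$ is $\pi$ times the $n$-th power sum of the $\ell+1$ reciprocal zeros of $\bar g$. It vanishes for $n<\ell$, and has norm at most $(n+1)\rho_2^n$ for $n\geq\ell$. By Lemma 3.3,
$$p_n=\lambda^n\pi+O\bigl((n+1)\rho_2^n\bigr)$$
uniformly in $\ell$. If $S=\mathbb Z$, the same estimate holds for $n$ times the $n$-th net trace of $(p_n)$, because the proper divisors of $n$ contribute $O(\lambda^{n/2})$.

Take $\ell$ large. For $n\ge\ell$, all coordinates of $p_n$ are then positive, and so are those of its net trace when $S=\mathbb Z$. For $n<\ell$, these quantities agree with those of $A$. This gives (3). Finally, increase $\theta$ within $(0,\rho)$ to obtain (2). ∎

Fix these data, and fix the radius $r$ of Section 3.3 so that
$$\theta<1/r<\rho .$$
If $S=\mathbb Z$, then $r<1$ as required. Put $q=\det(I-t\bar A)$. The only zero of $q$ in $|t|\le r$ is the simple zero $1/\lambda$. Moreover,
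$$p_n=(\lambda^n-\rho^n)\pi+O(\theta^n).\tag{2}$$

### 5.2 Short loops

A *loop of degree $j\ge1$* is a polynomial $1-cht^j$ with $h\in G$, $c\in S$, $c>0$ and $cr^j<1$. It is a unit of $\mathcal B$.

**Lemma 5.2.** *For every $K$ there is a diagonal matrix $D$ of loops such that $\tau_n(D)=p_n$ for $n\le K$ and $\tau_n(D)=O(\theta^n)$ for $n>K$. The implied constant is independent of $K$.*

*Proof.* We add loops of degrees $j=1,\dots,K$ in turn. Suppose the matrix $D_j$ of loops of degree less than $j$ satisfies $\tau_n(D_j)=p_n$ for $n<j$. Lemma 4.2 applied to $(I-tA)\oplus g^{-1}\oplus D_j^{-1}$ gives
$$p_j-\tau_j(D_j)=j\gamma_j,\qquad\gamma_j\in S^{\mathcal C}.$$
We show below that $\gamma_j\ge0$. Write each $\gamma_j(C)$ as a possibly empty sum of positive elements $c\in S$, and add a loop $1-ch_Ct^j$ for each summand. This makes the $j$-th trace correct. Since $\tau_j(D_j)\geq0$, we also have $j\gamma_j\le p_j$.

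*Case $S=\mathbb Z$.* Take every $c=1$. Then $p_j=\sum_{d\mid j}d\,\psi_{j/d}(\gamma_d)$. By Möbius inversion, $\gamma_j$ is the $j$-th net trace of $(p_n)$, so it is non-negative. For $n>K$, only loops of degree at most $n/2$ contribute to $\tau_n(D)$. Hence
$$\|\tau_n(D)\|\le\sum_{j\le n/2}\|p_j\|=O(\lambda^{n/2})=O(\theta^n).$$

*Case $S\ne\mathbb Z$.* Fix $\eta\in(0,1)$ in advance. By density, we can take every summand in degree $j$ to satisfy $c\le\eta\theta^j$. If $n$ is a proper multiple of $j$, the loops of degree $j$ contribute to $\tau_n$ a vector of norm
$$j\sum c^{n/j}\le\eta\|p_j\|\theta^{n-j}.$$
Put $\eta'=\eta\sum_{j\le K}\|p_j\|\theta^{-j}$. Choose $\eta$ so small that $\eta'\le1$ and, for each $n\le K$, every positive coordinate of $p_n$ exceeds $\eta'\theta^n$. This gives the bound for $n>K$. It also gives $\gamma_n(C)>0$ whenever $p_n(C)>0$.

Suppose $p_n(C)=0$. An earlier loop of degree $j\mid n$ and class $C'$ has $p_j(C')>0$. It contributes only to the coordinate $(C')^{n/j}$ of $\tau_n$, where $p_n$ is positive by (T). So no earlier loop contributes to the coordinate $C$, and $\gamma_n(C)=0$. ∎

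### 5.3 The positive series

The next lemma is a form of the monotonicity criterion of Steutel and van Harn [14].

**Lemma 5.3.** *Let $f=1-\sum_{n\ge1}\alpha_nt^n=\exp(-\sum_{n\ge1}\sigma_nt^n/n)$ be a real series, and put $\sigma_0=0$. If $\lambda\sigma_{n-1}\le\sigma_n\le\lambda^n$ for all $n\geq1$, then $n\alpha_n\ge\sigma_n-\lambda\sigma_{n-1}$.*

*Proof.* The series $f/(1-\lambda t)=\exp\sum(\lambda^n-\sigma_n)t^n/n$ is non-negative and has constant term $1$. Now compare coefficients in
$$-t\,\frac{df}{dt}=\frac f{1-\lambda t}\cdot\sum_{n\ge1}(\sigma_n-\lambda\sigma_{n-1})t^n.\qquad∎$$

**Proposition 5.4.** *There are $K$, a matrix $D$ as in Lemma 5.2, constants $c_1,c_2>0$, and a series $a=\sum_{n>K}a_nt^n\in R[[t]]$ such that:*

1. *$\tau(1-a)+\tau(g)+\tau(D)=\tau(I-tA)$;*
2. *$\|a(1-e)\|\le1/2$;*
3. *$c_1\rho^n\le a_n(h)\le c_2\rho^n$ for all $n>K$ and $h\in G$.*

*Proof.* Let $K$ be large, take $D$ from Lemma 5.2, and put $\sigma_n=p_n-\tau_n(D)$. Then $\sigma_n=0$ for $n\le K$. By (2),
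$$\sigma_n=(\lambda^n-\rho^n)\pi+O(\theta^n)\qquad(n>K),\tag{3}$$
with a constant independent of $K$.

We choose the $a_n$ recursively. Suppose $F_n=1-\sum_{K<j<n}a_jt^j$ has $\tau_j(F_n)=\sigma_j$ for $j<n$. Lemma 4.2 applied to $(I-tA)\oplus g^{-1}\oplus D^{-1}\oplus F_n^{-1}$ gives $\sigma_n-\tau_n(F_n)=n\gamma$ with $\gamma\in S^{\mathcal C}$.

Choose $a_n\in R$ with $\operatorname{tr}a_n=\gamma$ as follows. In each class $C$, take all coefficients but one within $\varepsilon_n$ of $\gamma(C)/|C|$, and let the last one make the sum correct. This ensures (1).

For $y\in\mathbb R[G]$, let $y^\natural$ be the central element with the same trace. Then $\|y^\natural\|=\|\operatorname{tr}y\|$, and our choice gives $\|a_n-a_n^\natural\|\le2|G|\varepsilon_n$.

Put $x=a(1-e)=\sum x_nt^n$, and let $\bar\sigma_n$ be the sum of the coordinates of $\sigma_n$. Since $\operatorname{tr}(y(1-e))=\operatorname{tr}y-\bar y\pi$, the identity $\tau(1-a)=\sum\sigma_nt^n/n$ yields
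$$\sum_{j\ge1}\frac{\operatorname{tr}x^j}j=\sum_{n>K}(\sigma_n-\bar\sigma_n\pi)\frac{t^n}n.\tag{4}$$
The element $a_n-x_n=\bar a_ne$ is central, so $x_n-x_n^\natural=a_n-a_n^\natural$. Therefore $\|x_n\|\le\|\operatorname{tr}x_n\|+2|G|\varepsilon_n$.

By (3), for $K$ large we have
$$\sum_{n>K}\bigl(\|\sigma_n-\bar\sigma_n\pi\|+2|G|\varepsilon_n\bigr)r^n\le\tfrac14 .$$
Let $\xi_N=\sum_{n\le N}\|x_n\|r^n$, so $\xi_0=0$. If $\xi_{N-1}\le1/2$, then (4) gives
$$\xi_N\le\tfrac14+\sum_{j\ge2}\xi_{N-1}^j/j\le\tfrac14+\xi_{N-1}^2\le\tfrac12 .$$
This proves (2).

Put $c_0=(\lambda-\rho)/(2\rho)$. By (3), for $K$ large and all $n>K$, we have $\bar\sigma_n\le\lambda^n$ and $\bar\sigma_n-\lambda\bar\sigma_{n-1}\ge c_0\rho^n$. At $n=K+1$ the second inequality holds because $\bar\sigma_K=0$. Lemma 5.3 applied to $1-\bar a$ gives $\bar a_n\ge c_0\rho^n/n$. Hence
$$a_n(h)=\frac{\bar a_n}{|G|}+x_n(h)\ge\frac{c_0\rho^n}{n|G|}-\frac{r^{-n}}2.$$
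As $\rho r>1$, this is positive for all $n>K$ once $K$ is large. Fix such a $K$.

By (1),
$$1-\bar a=\frac q{\bar g\,\det\bar D}.\tag{5}$$
The only pole of this rational function in $|t|\le r$ is a simple pole at $1/\rho$. Together with (2), this shows that each $a_n(h)/\rho^n$ has a non-zero limit. All terms with $n>K$ are positive, so (3) follows. ∎

### 5.4 Assembling the matrix

Conjugating $A$ by a permutation is a strong shift equivalence. We may thus assume that $\bar A$ has a $\lambda$-eigenvector with first coordinate $1$.

Pad $D$ with ones, so that $D=\operatorname{diag}(1,d_2,\dots,d_m)$ with $m\geq2$ at least the size of $A$. Let $M=(I-tA)\oplus I$ have size $m$, and put $\Delta=\operatorname{diag}(g^{-1},1,\dots,1)$.

**Proposition 5.5.** *There are approximable $U,V,W$ with $W_{11}=1$, an integer $N_0\geq1$ and a constant $c_3>0$ with the following property. The matrix*
$$P=I-UMV\Delta W$$
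*is non-negative, $P(0)=0$, and every real coefficient of $[t^n]P$ is at least $c_3\rho^n$ for $n\ge N_0$.*

*Proof.* **The matrix $P$.** Choose a monomial $\zeta\in tS[t]$ with positive coefficient and norm so small that
$$z=\zeta^2\sum_{i\ge2}d_i^{-1}\qquad\text{satisfies}\qquad\|z\|\le\frac{c_1}{2c_2}.$$
This is possible because $S$ is dense or $r<1$. Put
$$v=(1-z,\;d_2^{-1}\zeta,\dots,d_m^{-1}\zeta)^{\mathsf T},\qquad w=(1,\zeta,\dots,\zeta),$$
so that $wv=1$. Define
$$P=I-D(I-vaw)=(I-D)+(1-z,\zeta,\dots,\zeta)^{\mathsf T}\,a\,w .$$

Since $1/\rho<r$, each real coefficient of $[t^n](za)$ has absolute value at most $c_2\|z\|\rho^n\le c_1\rho^n/2$. Also $za$ vanishes in degrees at most $K$. So $(1-z)a$ is non-negative, with coefficients at least $c_1\rho^n/2$ in degrees $n>K$. As $I-D$ is non-negative, $P$ has the stated properties with $N_0=K+1+2\deg\zeta$.

**The matrix $W$.** Let $\iota$ be the first standard basis column, and set
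$$W=\Bigl(I-\sum_{i\ge2}v_iE_{i1}\Bigr)\Bigl(I+\sum_{i\ge2}\zeta E_{1i}\Bigr)\in\mathrm{El}_m(\mathcal B).$$
Then $Wv=\iota$, the first row of $W$ is $w$, and $W(0)=I$. Consequently
$$I-P=DW^{-1}\operatorname{diag}(1-a,1,\dots,1)\,W.\tag{6}$$

**The matrix $V$.** Let $(1,y_2,\dots,y_m)^{\mathsf T}$ be a real vector in the kernel of $\bar M(1/\lambda)$. For each $i\geq2$, choose reals $|\beta_n|\le\varepsilon_n$ recursively so that
$$f_i=\lambda y_it+(1-\lambda t)\sum_{n\ge1}\beta_nt^n$$
has coefficients in $S$. Then $f_i\in t\mathcal B$ and $f_i(1/\lambda)=y_i$. Put $V=I+\sum_{i\ge2}f_iE_{i1}$. The first column of $\bar M\bar V$ vanishes at $1/\lambda$.

If a real series $\phi=\sum\phi_jt^j$ of finite norm vanishes at $1/\lambda$, then
$$[t^n]\frac\phi{1-\lambda t}=-\sum_{j>n}\phi_j\lambda^{n-j}.$$
So $\phi/(1-\lambda t)$ has finite norm, because $\lambda r>1$. The polynomial $q/(1-\lambda t)$ has no zero in $|t|\le r$, so $\phi/q$ has finite norm too. Therefore
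$$\bar M\bar V=Q\operatorname{diag}(q,1,\dots,1),\tag{7}$$
where $Q$ has finite norm and determinant $1$.

**The matrix $U$.** Define, over $R[[t]]$,
$$U=DW^{-1}\operatorname{diag}\bigl((1-a)g,1,\dots,1\bigr)\,V^{-1}M^{-1}.$$
By (6), $UMV\Delta W=I-P$. We have $U(0)=I$. Since $\tau(V)=\tau(W)=0$, Proposition 5.4(1) gives $\tau(U)=0$.

It remains to show that $U$ and $U^{-1}$ have finite norm. We check the components at $e$ and at $1-e$ separately. At $e$, equations (5) and (7) give
$$\bar U=\bar D\,\bar W^{-1}\operatorname{diag}(1/\det\bar D,1,\dots,1)\,Q^{-1}.$$
Each factor and its inverse have finite norm.

At $1-e$, the polynomial $g$ is the identity, and $1-a$ has finite norm and an inverse of finite norm by Proposition 5.4(2). The inverse of $M$ has finite norm there, because $A(1-e)$ has spectral radius less than $\theta<1/r$. The factors $D,V,W$ lie in $\mathrm{GL}_m(\mathcal B)$.

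Thus $U\in\mathrm{GL}_m(\mathcal B)$, and $U$ is approximable by Proposition 4.3. ∎

## 6 Local-global principle over $R_+[t]$

We keep the notation of Section 5. The next lemma plays the part of Pólya's theorem: after multiplication by $g^{-1}$, the sign of one real value determines the signs of all coefficients of high degree.

**Lemma 6.1.** *There is $\kappa>0$ such that every $u\in R[t]$ satisfies*
$$[t^n](ug^{-1})=\kappa\,\bar u(1/\rho)\,\rho^n e+O(\theta^n).$$
*Suppose $\bar u(1/\rho)>0$, and let $\alpha$ be the part of $ug^{-1}$ of degree less than $N$. For all large $N$, the polynomial $u-\alpha g$ is a non-zero element of $t^NR_+[t]$ of degree at most $N+\ell$.*

*Proof.* We have $ug^{-1}=u(1-e)+(\bar u/\bar g)e$. The estimate follows from Lemma 5.1(2) by partial fractions. The constant $\kappa$ is positive because $\bar g$ is decreasing at $1/\rho$.

The polynomial $u-\alpha g=(ug^{-1}-\alpha)g$ is divisible by $t^N$. For $N>\deg u$, it agrees with $\alpha b$ in degrees at least $N$. These degrees involve only coefficients of $\alpha$ of degree at least $N-\ell-1$, which are strictly positive for large $N$. ∎

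**Proposition 6.2.** *Let*
$$L=\begin{pmatrix}I-P_0&-u\\-w&g\end{pmatrix}$$
*be a matrix over $R[t]$, where $u$ is a column and $w$ is a row. Suppose that all entries of $\bar u(1/\rho)$ and $\bar w(1/\rho)$ are positive. Suppose also that $P'=P_0+ug^{-1}w$ is non-negative, with $P'(0)=0$. Then $L$ is equivalent to $I-tA'$ for a $G$-primitive $A'$.*

*Proof.* Let $N$ be large, and in particular larger than the degrees of $P_0$ and $w$. Let $\alpha$ and $\beta$ be the parts of $ug^{-1}$ and $g^{-1}w$ of degree less than $N$. Put $u'=u-\alpha g$ and $w'=w-g\beta$. By Lemma 6.1, all their entries are non-zero elements of $t^NR_+[t]$ of degree at most $N+\ell$. We have
$$\begin{pmatrix}I&\alpha\\0&1\end{pmatrix}L\begin{pmatrix}I&0\\\beta&1\end{pmatrix}=I-\begin{pmatrix}P_1&u'\\w'&b\end{pmatrix},$$
where
$$P_1=P_0+\alpha w+u'\beta=P'-u'g^{-1}w'.$$

In degrees less than $2N$, the matrix $P_1$ agrees with $P'$. In degrees at least $2N$, it agrees with $u'\beta$. Those degrees involve only coefficients of $\beta$ of degree at least $N-\ell$, which are positive by Lemma 6.1. So $P_1$ is a matrix over $tR_+[t]$, and Lemma 3.2 applies. ∎

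We can now prove the main theorem.

**Theorem 2.1** (restated). *A square matrix $A$ over $R$ is strong shift equivalent over $R$ to a $G$-primitive matrix if and only if it satisfies (P) and (T).*

*Proof.* Necessity, and the degenerate case $S=\mathbb Z$, $\lambda\le1$, are treated in Appendix A. In all other cases Proposition 5.5 applies.

Choose $U',V',W'\in\mathrm{El}_m(R[t])$ that are congruent to $U,V,W$ modulo $t^{N_0}$ and within distance $\delta<1$ of them. Put
$$X=U'MV',\qquad P'=I-X\Delta W'.$$
As $g$ is central and $g\Delta$ is a polynomial matrix, $g(P'-P)$ has norm $O(\delta)$ and is divisible by $t^{N_0}$. The coefficients of $g^{-1}$ are $O(\rho^n)$, and $1/\rho<r$. Hence
$$\|[t^n](P'-P)\|=O(\delta\rho^n)$$
uniformly in $n$. For small $\delta$, it follows that $P'$ is non-negative, that $P'(0)=0$, and that all real coefficients of $[t^n]P'$ are at least $c_3\rho^n/2$ for $n\ge N_0$.

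We now absorb the multiplier into one extra row and column. The polynomial matrix
$$L=\begin{pmatrix}X&0\\0&1\end{pmatrix}\begin{pmatrix}I&0\\-b\iota^{\mathsf T}&1\end{pmatrix}\begin{pmatrix}I&\iota\\0&1\end{pmatrix}\begin{pmatrix}W'&0\\0&1\end{pmatrix}=\begin{pmatrix}XW'&X\iota\\-b\iota^{\mathsf T}W'&g\end{pmatrix}$$
is equivalent to $I-tA$. It has the shape required in Proposition 6.2, with
$$P_0=I-XW',\qquad u=-X\iota,\qquad w=b\iota^{\mathsf T}W'.$$
Since $1+bg^{-1}=g^{-1}$, we have $P_0+ug^{-1}w=I-X\Delta W'=P'$.

By Lemma 6.1, the lower bound on the coefficients of $P'$ forces $\bar u_i(1/\rho)\,\bar w_j(1/\rho)>0$ for all $i,j$. As $\bar b(1/\rho)=1$, the number $\bar w_1(1/\rho)=\bar W'_{11}(1/\rho)$ is within $\delta$ of $1$. So all these values are positive.

Proposition 6.2 now shows that $I-tA$ is equivalent to $I-tA'$ with $A'$ a $G$-primitive matrix. Lemma 3.1 completes the proof. ∎

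## 7 Application to group extensions

A matrix over $\mathbb Z_+[G]$ is the adjacency matrix of a graph whose edges are labelled by elements of $G$. It presents a $G$-extension of the edge shift of that graph. The number $o_n(C)$ counts the periodic orbits of the edge shift that have least period $n$ and label in $C$. Theorem 2.1 shows that non-negativity of these counts, together with (P), is the only restriction on the algebraic strong shift equivalence class of a mixing extension.

*Proof of Theorem 2.3.* The ordinary traces of $\tilde A^n$ and $\bar A^n$ are $|G|\,s_n(\{1\})$ and $\sum_Cs_n(C)$. Hence the sequence $(s_n)$ determines both non-zero spectra, and so determines whether (P) and (T) hold. By Theorem 2.1, any matrix with the same traces as $A$ is strong shift equivalent to a $G$-primitive matrix.

If $J$ is nilpotent, its image in every complex representation of $G$ is nilpotent. Characters span the class functions, so $\operatorname{tr}J^n=0$ for all $n$. This proves (1).

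If $G$ is abelian, then $-\log\det(I-tA)=\sum s_nt^n/n$, so the determinant and the traces determine each other. This proves (2). Applying Theorem 2.1 to the companion matrix proves the last assertion. ∎

*Proof of Theorem 2.4.* Condition (P) concerns the roots of two integer polynomials, so it is decidable. Suppose it holds. If $\lambda\le1$, the answer is yes by Appendix A.

Otherwise, compute a rational $\theta<\lambda$ that bounds the moduli of the other eigenvalues. With $k$ the size of $A$, Lemma 3.3 gives
$$n\,o_n(C)\ge\lambda^n/|G|-k|G|\theta^n-n(k|G|+1)\lambda^{n/2}.$$
The right side is positive beyond a computable value of $n$. So (T) reduces to finitely many inequalities between rationals. ∎

## References

1. M. Boyle. Open problems in symbolic dynamics. *Contemp. Math.* 469, 2008.
2. M. Boyle and D. Handelman. The spectra of nonnegative matrices via symbolic dynamics. *Ann. of Math.* 133, 1991.
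3. M. Boyle and D. Handelman. Algebraic shift equivalence and primitive matrices. *Trans. Amer. Math. Soc.* 336, 1993.
4. M. Boyle and S. Schmieding. Strong shift equivalence and the generalized spectral conjecture for nonnegative matrices. *Linear Algebra Appl.* 498, 2016.
5. M. Boyle and S. Schmieding. Finite group extensions of shifts of finite type: K-theory, Parry and Livšic. *Ergodic Theory Dynam. Systems* 37, 2017.
6. M. Boyle and S. Schmieding. Strong shift equivalence and algebraic K-theory. *J. Reine Angew. Math.* 752, 2019.
7. M. Boyle and S. Schmieding. Symbolic dynamics and the stable algebra of matrices. In *Groups and Graphs, Designs and Dynamics*, Cambridge University Press, 2024.
8. R. Dong. Solving homogeneous linear equations over polynomial semirings. *STACS*, 2023. arXiv:2209.13347.
9. D. Harbater. Convergent arithmetic power series. *Amer. J. Math.* 106, 1984.
10. G. H. Hardy, J. E. Littlewood and G. Pólya. *Inequalities*, 2nd edition. Cambridge University Press, 1952.
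11. K. H. Kim, N. S. Ormes and F. W. Roush. The spectra of nonnegative integer matrices via formal power series. *J. Amer. Math. Soc.* 13, 2000.
12. T. J. Laffey. A constructive version of the Boyle–Handelman theorem on the spectra of nonnegative matrices. *Linear Algebra Appl.* 436, 2012.
13. M. Soittola. Positive rational sequences. *Theoret. Comput. Sci.* 2, 1976.
14. F. W. Steutel and K. van Harn. Discrete analogues of self-decomposability and stability. *Ann. Probab.* 7, 1979.

## A Omitted proofs

*Proof of Lemma 3.2.* For each monomial $cht^j$ in $B_{ii'}$, draw a path of $j$ edges from $i$ to $i'$ through new vertices. Give its first edge the weight $ch$ and its other edges the weight $1$. Let $A'$ be the weighted adjacency matrix.

In $I-tA'$, eliminate the new vertices one at a time, using their diagonal entries $1$ as pivots. This shows that $I-tA'$ is equivalent to $I-B$.

The graph is strongly connected. Its last original vertex lies on closed paths of lengths $\ell$ and $\ell+1$ with every label in $G$. Hence any two vertices are joined by paths of every sufficiently large length and every label. So $A'$ is $G$-primitive. ∎

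*Proof of Lemma 3.3.* For an irreducible character $\chi$ of $G$, let $A_\chi$ be the image of $A$ in the corresponding representation. Orthogonality of characters gives
$$s_n(C)=\pi(C)\sum_\chi\chi(C^{-1})\operatorname{Tr}(A_\chi^n),$$
where $\operatorname{Tr}$ is the ordinary trace. The matrix $\tilde A$ is similar over $\mathbb C$ to the direct sum of $\chi(1)$ copies of each $A_\chi$.

By (P), the eigenvalue $\lambda$ occurs once, at the trivial character, and contributes $\pi(C)\lambda^n$. The other eigenvalues contribute at most $\pi(C)\sum_\chi k\chi(1)^2\theta^n=\pi(C)\,k|G|\theta^n$ in absolute value. Sum over $C$. ∎

*Necessity in Theorem 2.1.* A move $XY\sim YX$ preserves the traces $s_n$ and the non-zero spectra of $\tilde A$ and $\bar A$. We may therefore assume that $A$ is $G$-primitive.

Then $\tilde A$ and $\bar A$ are primitive, and a positive eigenvector of $\bar A$ lifts to one of $\tilde A$. The Perron–Frobenius theorem gives (P).

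The number $s_n(C)$ is the total weight of the closed paths of length $n$ with label in $C$. Repeating such a path $j$ times gives (T) for $S\ne\mathbb Z$.

For $S=\mathbb Z$, read the coefficients of $A$ as numbers of parallel edges. Let $o'_d(C)$ count the periodic orbits of least period $d$ with label in $C$. Then $s_n=\sum_{d\mid n}d\,\psi_{n/d}(o'_d)$, and Möbius inversion gives $o_n=o'_n\ge0$. ∎

*The degenerate case in Theorem 2.1.* Let $S=\mathbb Z$, and suppose (P) holds with $\lambda\le1$. The product of the non-zero eigenvalues of $\tilde A$ is a non-zero integer. So $\lambda=1$ and all other eigenvalues vanish. Then $1=\operatorname{Tr}\tilde A=|G|\,s_1(\{1\})$, so $G$ is trivial.

An integer matrix with integer eigenvalues can be triangularized over $\mathbb Z$, and conjugation is a strong shift equivalence. We may thus take $A$ triangular with diagonal $(1,0,\dots,0)$. Then $I-tA$ is equivalent to $1-t$. By Lemma 3.1, $A$ is strong shift equivalent to the primitive matrix $(1)$. ∎

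## B Comparison with earlier methods

With [8] we share the use of a multiplier to obtain non-negative coefficients. In that paper, the local problem is solved with semiorderings and real places, and the multiplier is $(1+X)^p$. Here the local problem is solved on a disc, by Proposition 4.3. The multiplier is $g^{-1}$, and its effect is governed by the single real point $1/\rho$. The use of a dominant geometric tail to absorb terms of either sign goes back to Soittola's theorem on positive rational series [13].

Working with polynomial matrices, and dividing $\det(I-tA)$ by factors $1-t^j$ to remove the short orbits, are ideas from the proof of Kim, Ormes and Roush [11]. That proof constructs a matrix with a prescribed determinant. Ours transforms $I-tA$ itself by elementary operations, so it preserves every invariant of strong shift equivalence. Lemma 5.3 supplies the coefficient positivity that the construction needs.

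Boyle and Schmieding [4] shrink a nilpotent summand within its class and then absorb it into a primitive matrix. Proposition 4.3 performs a comparable shrinking for every invertible matrix over $\mathcal B$ with constant term $I$ and zero trace series, including when $S=\mathbb Z$. Rounding a series by multiplying it by another with bounded coefficients is a device from Harbater's theory of arithmetic power series [9].

Unlike Laffey's construction [12], our proof gives no explicit bound on the size of the primitive matrix.
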